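\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remarks}{Remarks}
\newtheorem*{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\mfa}{\mathfrak{a}}
\newcommand{\mfd}{\mathfrak{d}}
\newcommand{\mfm}{\mathfrak{m}}
\newcommand{\mfp}{\mathfrak{p}}
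\newcommand{\mfq}{\mathfrak{q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\Nm}{Nm}

\begin{document}
\title[Bubbles of primes and the Poisson law]{Bubbles of Primes and the Poisson Law in Number Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a number field of unit rank at least $2$. We prove unconditionally that every limiting distribution of the prime elements of $K$, ordered by height and viewed at the scale of their mean spacing, is a Poisson process of random intensity. It follows that bubbles of $k$ primes from a given residue class, or a given Chebotarev class, occur with at least their conjectured frequency. It also follows that every pattern of residues occurs for almost every prime modulus, and that the ratios of the distances from a prime to its nearest neighbors obey the Poisson law exactly.
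\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

Shiu \cite{shiu} showed that each reduced class modulo $q$ contains strings of $k$ consecutive primes, for every $k$. Thorne \cite{thorne} carried this over to imaginary quadratic fields, where strings are replaced by ``bubbles'': balls in which all the primes are congruent up to units.

Much more is expected. Gallagher \cite{gallagher} deduced from the prime tuples conjecture that the primes look locally like a Poisson process. Each pattern of $k$ reduced classes should likewise occur among consecutive primes with frequency $\phi(q)^{-k}$; see \cite{LOS}, and see \cite{KRR} for related conjectures in number fields.

The Maynard--Tao sieve gives part of this picture. It produces Shiu strings of bounded length \cite{BFT}, and it extends to number fields \cite{CHLPT}. Maynard \cite{maynard} proved that Shiu strings have frequency $\gg (2q)^{-\exp(Ck)}$. Lau \cite{lau1} found many nonconstant patterns, but his method cannot prescribe them. Chebotarev sets have bounded gaps \cite{thorner}, but the primes so obtained need not be consecutive. As for spacings, a positive proportion of gaps exceed $C\log p$ for each $C$ \cite{openai}. That a positive proportion lie in any given window $(\alpha\log p,\beta\log p)$ is known under the Elliott--Halberstam conjecture \cite{lau2}.

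We show that when there are two independent units, the whole Poisson law holds unconditionally, apart from a possible randomness in the intensity. This covers every number field of degree at least $5$, as well as the totally real cubic fields and the quartic fields with a real place.

Let $K$ have degree $d$, and write $V=K\otimes\R=V_1\times\dots\times V_n$, where $V_i$ is $\R$ or $\mathbb{C}$ and has dimension $d_i$. The unit rank is $r=n-1$, and \emph{we assume throughout that $r\ge2$}. Put $|x|_i=|x_i|^{d_i}$, and define the height
\[
\Ht(x):=\prod_{i=1}^n\max(1,|x|_i).
\]
Let $\calP\subset V$ be the set of prime elements of $\calO_K$, and let $\calP(N)$ be the finite set of those with height at most $N$. Densities of subsets of $\calP$ are taken with respect to $\calP(N)$. We normalize volume so that $\calO_K$ has covolume $1$. If $\rho$ is the residue of $\zeta_K(s)$ at $s=1$, then the mean spacing at height $N$ is
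\[
L:=(\rho\log N)^{1/d}.
\]

Call a subset of $\calP$ \emph{stable} if it is preserved by a subgroup of finite index in $\calO_K^\times$. Residue classes are stable, and so is any set defined by a condition on the ideal $(\pi)$. A point process with colors in a finite set $\calC$ is \emph{mixed Poisson} if there are random variables $Z_c\ge0$, $c\in\calC$, conditionally on which the color classes are independent Poisson processes with constant intensities $Z_c$.

\begin{theorem}\label{thm_poisson}
Color $\calP$ with finitely many colors, each color class being stable. Choose $x$ uniformly from $\{x\in V:\Ht(x)\le N\}$, and let $\Xi_N$ be the colored point process $(\calP-x)/L$.

Then every sequence $N\to\infty$ has a subsequence along which $\Xi_N$ converges in distribution, and every such limit is mixed Poisson. Along the subsequence, the proportion of $\calP(N)$ with color $c$ tends to $\E Z_c$.
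\end{theorem}

Many questions can be answered without knowing the law of the $Z_c$. Fix a Euclidean norm on $V$. Given $\pi\in\calP$, list the primes as $\pi=\pi_0,\pi_1,\pi_2,\dots$ in order of distance from $\pi$, breaking ties arbitrarily. For all $\pi$ outside a set of density zero, $\pi_0,\dots,\pi_{k-1}$ are exactly the primes in some ball centered at $\pi$.

\begin{theorem}\label{thm_bubbles}
Let $\calA\subset\calP$ be stable, with lower density $\delta$. For every $k$, the primes $\pi$ with $\pi_0,\dots,\pi_{k-1}\in\calA$ have lower density at least $\delta^k$.

In particular, if $(a,\mfq)=1$, then the primes $\pi$ with
\[
\pi_0\equiv\pi_1\equiv\dots\equiv\pi_{k-1}\equiv a\pmod{\mfq}
\]
have lower density at least $\phi(\mfq)^{-k}$, the conjectured value.
\end{theorem}

Say that a pattern $(a_0,\dots,a_{k-1})$ of reduced classes modulo $\mfq$ \emph{occurs} if the primes $\pi$ with $\pi_j\equiv a_j$ for all $j<k$ have positive upper density. Call $\mfq$ \emph{exceptional} if some pattern, of some length, does not occur.

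\begin{theorem}\label{thm_patterns}
Any family of pairwise coprime exceptional moduli satisfies
\[
\sum_{\mfq}\frac1{\phi(\mfq)-1}\le7 .
\]
Thus all patterns of all lengths occur for every prime modulus outside a set of Dirichlet density zero. Moreover, for every $\mfq$ there is a set of at least $\phi(\mfq)/8$ reduced classes such that all patterns drawn from this set occur.
\end{theorem}

Finally, let $s_j(\pi)$ be the volume of a ball of radius $\|\pi_j-\pi\|$, divided by $\rho\log\Ht(\pi)$.

\begin{theorem}\label{thm_spacings}
For $t_1,\dots,t_k\in[0,1]$, the primes $\pi$ with $s_j(\pi)/s_{j+1}(\pi)\le t_j$ for $1\le j\le k$ have density exactly $t_1t_2^2\cdots t_k^k$. For $0\le\alpha<\beta$, the primes with $\alpha<s_1(\pi)<\beta$ have positive lower density.
\end{theorem}

\begin{remarks}
No equidistribution hypothesis is imposed on $\calA$ in Theorem \ref{thm_bubbles}. In this generality the statement is false over $\Q$, as one sees by taking every second prime. Our method says nothing about fields of unit rank $0$ or $1$, which include those treated in \cite{shiu} and \cite{thorne}, and it gives no rate of convergence.

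For general colorings the intensities really are random; consider the sign of $\pi$ at a real place. For residue classes they should be constant, but we do not prove this. With a single color we have $\E Z=1$, so that Gallagher's law is equivalent to $\E Z^2\le1$. This is an upper bound for the average number of prime \emph{pairs}.
\end{remarks}

\begin{example}
Let $K=\Q(2\cos\frac{2\pi}7)$, which has class number $1$ and in which $2$ is inert. The primes which are $\equiv1\pmod 2$ together with their nine nearest neighbors have lower density at least $7^{-10}$. Those for which $X^5-X-1$ splits completely modulo all ten primes have lower density at least $120^{-10}$. The nearest neighbor is at most half as far away as the second nearest for exactly one eighth of the primes.
\end{example}

The proof uses only two properties of a limit of the $\Xi_N$. It is invariant under translations and under a group of units, and it obeys the upper bound sieve. We show that these properties determine its structure.

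\begin{theorem}\label{thm_rigid}
Let $n\ge3$, and let $\Gamma$ be a cocompact lattice in the group $A=\{a\in V:\prod_i|a|_i=1\}$. Let $\Xi$ be a finitely colored point process on $V$ whose law is invariant under translations and under multiplication by $\Gamma$. Suppose that for some $C_0$, for all $k$, and for all Borel $E\subset V^k$,
\begin{equation}\label{moment}
\E\,\#\{k\text{-tuples of distinct points of $\Xi$ lying in }E\}\le(C_0k)^k\vol(E).
\end{equation}
Then $\Xi$ is mixed Poisson.
\end{theorem}

Here is the idea. If $\Xi$ is not mixed Poisson, then some of its points see different statistics from a typical location. Averaging over the diagonal group makes the difference visible even in a sparse random sample of $\Xi$. The sample therefore confines these points to a set of small volume.

Now take a window with $M$ points, and record each $V_i$-coordinate to within volume $1/M$. The confinement holds for about $(\log M)^{r}$ shapes of box at once, and we show that it leaves each point with entropy little more than $\log M$. On the other hand, \eqref{moment} with $k\asymp M$ forces entropy about $r\log M$. For $r\ge2$ these are incompatible.

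The use of entropy against a higher rank action is inspired by measure rigidity \cite{rudolph,EKL}, although we need no theorem from that subject. We also borrow the ``pinning'' argument of Montanari \cite{montanari} and Raghavendra and Tan \cite{RT}. Fr\k{a}czyk and Machado \cite{FM} study the related problem of random sets invariant under the full affine special linear group.

Section \ref{sec_primes} contains the arithmetic input. Section \ref{sec_entropy} contains the entropy argument, from which we deduce Theorem \ref{thm_rigid} in Section \ref{sec_rigid}. The results on primes follow in Section \ref{sec_proofs}.

\medskip
\noindent{\bf Setup and notation.}
We write $h_K$ for the class number, $\omega_K$ for the number of roots of unity, and $\phi(\mfq)=|(\calO_K/\mfq)^\times|$. Implied constants may depend on $K$. A configuration is a locally finite counting measure on $V\times\calC$, and configurations carry the vague topology. Translations and linear maps move points and preserve their colors. Under \eqref{moment}, no two points share a position. We refer to \cite{LP} for the basic theory of point processes.

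\section{Primes of bounded height}\label{sec_primes}

For $x\in V^\times$ put $y(x)=(\log|x|_i)_i$ and $\nu(x)=\prod_i|x|_i$. Let $U\cong\Z^r$ be generated by a system of fundamental units, and let $\Pi$ be a fundamental parallelotope of the lattice $y(U)$. Set
\[
F:=\{x\in V^\times:\nu(x)\le1,\ y(x)\in\Pi+\R(d_1,\dots,d_n)\}.
\]
The sets $uN^{1/d}F$, $u\in U$, tile $\{0<\nu\le N\}$. The set $F$ is bounded, has Lipschitz boundary, and has volume $\omega_K\rho/h_K$ (\cite{lang}, Chapter VI).

Every ideal $\mfa$ is a multiple of one of finitely many fixed ideals by an element whose conjugates have comparable sizes. It therefore has a fundamental parallelotope of diameter $\ll(\Nm\mfa)^{1/d}$. So a coset of $\mfa$ has $O(1+t^d/\Nm\mfa)$ points in a ball of radius $t$. For $\Nm\mfa\le N$ it has
\begin{equation}\label{lattice}
\frac{N\vol(F)}{\Nm\mfa}+O\big((N/\Nm\mfa)^{1-1/d}\big)
\end{equation}
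points in $uN^{1/d}F$. This is uniform in $u$, because $u$ permutes the cosets.

Write
\[
R(N):=\{\Ht(x)\le N\},\qquad R(N,b):=\{\nu(x)\le N,\ |x|_i\ge e^b\text{ for all }i\}.
\]
For $b\ge0$ the second set is contained in the first.

\begin{lemma}\label{lem_count}
There is $c_0>0$ with the following property. Put $v(N)=c_0\vol(F)N(\log N)^r$. If $R=R(N)$, or $R=R(N,b)$ with $0\le b=O(\sqrt{\log N})$, then
\[
\vol(R)\sim v(N),\qquad\#(\calP\cap R)\sim\frac{v(N)}{\rho\log N}.
\]
The set $R(N,0)$ meets $(c_0+o(1))(\log N)^r$ of the tiles $uN^{1/d}F$.

Each reduced class modulo $\mfq$ has density $1/\phi(\mfq)$ in $\calP$. If a set of ideals has natural density $\delta$ among the principal prime ideals, then its generators have density $\delta$ in $\calP$.
\end{lemma}

\begin{proof}
Let $m(x)=\#\{u\in U:ux\in R\}$. A point $x$ with $0<\nu(x)\le N$ lies in $R$ if all $y_i(x)\ge b$, and can lie in $R$ only if all $y_i(x)\ge-\log(N/\nu(x))$. (For $R=R(N)$ take $b=0$.) Counting points of $y(U)$ in the two resulting simplices gives
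\[
m(x)=(c_0+o(1))(\log N)^r\qquad\text{for }N/\log^2N\le\nu(x)\le N,
\]
and $m(x)\ll(\log N+\log(N/\nu(x)))^r$ for smaller $\nu(x)$.

Integrating $m$ over $N^{1/d}F$ gives the volume. A principal ideal $(\pi)$ has $\omega_Km(\pi)$ generators in $R$. The prime ideal theorem for the principal class therefore gives the count of primes, and the last assertion follows in the same way.

The same lattice count applies to a coset of any subgroup of finite index in $\calO_K^\times$. An ideal has a generator $\equiv a\pmod\mfq$ exactly when it lies in the ray class of $(a)$, and these generators then form one coset of the units $\equiv1\pmod\mfq$. By the prime ideal theorem for ray classes, all reduced classes have the same density.

Finally, if $R(N,0)$ meets $uN^{1/d}F$, then after scaling up it does so at a point with $\nu=N$. Hence $y(uN^{1/d})$ lies within $O(1)$ of the simplex $\{y_i\ge0,\ \sum y_i=\log N\}$. This gives the upper bound for the number of tiles, and the volume gives the lower bound.
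\end{proof}

Put $R^*=R(N,\sqrt{\log N})$. The next estimate is standard in nature. What matters for us is that its constant is at most $(2k)^k$.

\begin{proposition}\label{prop_sieve}
Fix nonempty bounded open boxes $B_1,\dots,B_k\subset V$ and reduced classes $a_1,\dots,a_k$ modulo $\mfq$. For $x$ uniform in $R^*$, the expected number of tuples of distinct primes $p_1,\dots,p_k$ with $p_i\in x+LB_i$ and $p_i\equiv a_i\pmod\mfq$ is at most
\[
\big(2^kk!+o(1)\big)\prod_{i=1}^k\frac{\vol(B_i)}{\phi(\mfq)} .
\]
\end{proposition}

\begin{proof}
There are $\ll N^{1/2}(\log N)^r$ primes of norm at most $N^{1/2}$ and height at most $2N$. Tuples containing one of them contribute $o(1)$, and we discard these.

Fix $\eps>0$ and $w>k$, and let $\mfm$ be a multiple of $\mfq$ divisible by all prime ideals of norm at most $w$. By summing over lifts of the $a_i$, it suffices to prove the bound with $\mfm$ in place of $\mfq$, up to a factor which tends to $1$ as $\eps\to0$ and $w\to\infty$.

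Write $x=z+\theta$, where $z\in\mfm$ and $\theta$ lies in a fixed bounded fundamental domain for $\mfm$. Then $z\in R((1+\eps)N,0)$ for large $N$. We have $p_i=z+h_i$, where the $h_i\in\theta+LB_i$ are distinct and $h_i\equiv a_i\pmod\mfm$. There are $(1+o(1))L^d\vol(B_i)/\Nm\mfm$ choices of $h_i$.

Fix the $h_i$, and put $\Delta=\prod_{i<j}(h_i-h_j)$ and $D=N^{1/2-\eps}$. Then $z$ avoids $k$ classes modulo each $\mfp\nmid\mfm\Delta$ of norm at most $D$. Apply Selberg's sieve (\cite{HR}, Theorem 3.2, whose proof is unchanged for ideals) in each tile, using \eqref{lattice}. The number of possible $z$ is at most
\[
\frac{(1+\eps+o(1))v(N)}{G\,\Nm\mfm}+O\big(N^{1-2\eps/d}(\log N)^{O(1)}\big),
\]
where
\begin{align*}
G&=\sum_{\substack{\Nm\mfd\le D\\(\mfd,\mfm\Delta)=1}}\mu^2(\mfd)\prod_{\mfp\mid\mfd}\frac k{\Nm\mfp-k}
\ \ge\sum_{\substack{\Nm\mfa\le D\\(\mfa,\mfm\Delta)=1}}\frac{\tau_k(\mfa)}{\Nm\mfa}\\
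&\ge(1+o(1))\frac{(\rho\log D)^k}{k!}\prod_{\mfp\mid\mfm\Delta}\Big(1-\frac1{\Nm\mfp}\Big)^k .
\end{align*}
Sum over the $h_i$, integrate over $\theta$, and divide by $\vol(R^*)$. The expectation is at most
\[
\frac{(1+\eps+o(1))\,k!}{(1/2-\eps)^k}\prod_i\frac{\vol(B_i)}{\phi(\mfm)}
\]
times the average of $\prod_{\mfp\mid\Delta,\,\mfp\nmid\mfm}(1-1/\Nm\mfp)^{-k}$.

This product is $1$ if $k=1$. Otherwise, by the inequality of the arithmetic and geometric means, it is at most the mean over $i<j$ of
\[
\sum_{\substack{\mfd\mid h_i-h_j\\(\mfd,\mfm)=1}}\mu^2(\mfd)\prod_{\mfp\mid\mfd}g(\mfp),\qquad
g(\mfp)=\Big(1-\frac1{\Nm\mfp}\Big)^{-k^3}-1\ll_k\frac1{\Nm\mfp}.
\]
Only ideals with $\Nm\mfd\ll L^d$ appear. Each does so for a proportion $\ll1/\Nm\mfd+\Nm\mfm/L^d$ of the tuples, with a constant independent of $\mfm$. The second term contributes $o(1)$ in total. The first, summed over $\mfd\ne(1)$, is bounded by the tail $\Nm\mfd>w$ of a convergent series. So the average is as close to $1$ as we please when $w$ is large.
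\end{proof}

\section{Special points and local sets}\label{sec_entropy}

In this section and the next we identify $V$ with $\R^d$ and use ordinary Lebesgue measure. This affects only the constant in \eqref{moment}. Put $W=[0,1)^d$.

For $t\in\Z^n$ write $|t|=\sum t_i$, and let $g_t$ be the map which multiplies each $V_i$ by $4^{t_i/d_i}$. Let $\calD_t$ be the partition of $V$ into the boxes $g_t^{-1}(W+z)$, $z\in\Z^d$, and let $D_t(x)$ be the box containing $x$. These boxes have volume $4^{-|t|}$, and $\calD_t$ refines $\calD_s$ when $t\ge s$ coordinatewise. We write $e_1,\dots,e_n$ for the standard basis of $\Z^n$, and $\one=\sum e_l$. Finally, put $\Lambda=\{g_t:|t|=0\}$.

Call a colored point process $\Xi$ \emph{admissible} if it satisfies \eqref{moment} and its law $\PP$ is invariant under translations and under $\Lambda$. Its Palm measure is
\[
\PP^0(\calS):=\E\,\#\{x\in\Xi\cap W:\Xi-x\in\calS\}.
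\]
Here $W$ may be replaced by any set of volume $1$, so the finite measure $\PP^0$ is $\Lambda$-invariant. The \emph{$\delta$-thinning} $\Xi'$ of $\Xi$ is obtained by keeping each point independently with probability $\delta$.

\begin{definition}
A \emph{local set} of depth $j$ is a union $\calE(\Xi')$ of boxes of $\calD_{j\one}$ with the following property. Whether a box belongs to it is decided, by one rule common to all boxes, from the numbers of points of $\Xi'$ of each color in the boxes of $\calD_{j\one}$ within a bounded distance.
\end{definition}

\begin{proposition}\label{prop_key}
Let $\Xi$ be admissible, and let $\calS$ be a $\Lambda$-invariant Borel set with $\PP^0(\calS)>0$. Let $\Xi_1=\{x\in\Xi:\Xi-x\in\calS\}$ be the corresponding set of ``special'' points. Then there are $\delta,\eps>0$ such that no local set $\calE=\calE(\Xi')$ of the $\delta$-thinning satisfies
\begin{equation}\label{predict}
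\E\vol(\calE\cap W)\le\eps,\qquad\E\,\#\big((\Xi_1\cap W)\setminus\calE\big)\le\eps .
\end{equation}
\end{proposition}

\begin{proof}
Suppose that $\calE$ has depth $j$ and satisfies \eqref{predict}. Implied constants may depend on $\PP$ and $\calS$, but not on $\delta$, $\eps$ or $\calE$. We take an integer $m$ which is large in terms of all of these, and put $M=4^m$. Entropies and logarithms are to base $4$.

\medskip
\noindent{\bf Sampling the special points.}
Let $(\Theta,\Theta_1,\Theta')=g_{me_1}^{-1}(\Xi,\Xi_1,\Xi')$. Whenever $|t|=m$, the triple $g_t(\Theta,\Theta_1,\Theta')$ has the same law as $(\Xi,\Xi_1,\Xi')$.

The number of points in $\Theta_1\cap W$ has mean $\PP^0(\calS)M$ and second moment $O(M^2)$. By the Paley--Zygmund inequality, with probability $\gg1$ it is at least $T:=\lfloor\PP^0(\calS)M/2\rfloor$. We condition on this event for the rest of the proof. Doing so multiplies expectations of nonnegative quantities by $O(1)$.

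Let $X_1,\dots,X_T$ be a uniformly random ordered sample of distinct points of $\Theta_1\cap W$, and put $\bar X_i=D_{m\one}(X_i)$. Since $T!/(T-k)!\ge(T/e)^k$, it follows from \eqref{moment} that
\begin{equation}\label{density}
(X_1,\dots,X_k)\text{ has density at most }(Ck)^k\text{ on }W^k\qquad(k\le T),
\end{equation}
where $C=O(1)$. The boxes of $\calD_{m\one}$ have volume $M^{-n}$, so the case $k=T$ gives
\begin{equation}\label{total}
H(\bar X_1,\dots,\bar X_T)\ge T\big((n-1)m-O(1)\big).
\end{equation}

Let $Y$ record the number of points of $\Theta'$ of each color in each box of $\calD_{m\one}$ inside $[-1,2)^d$. We can specify $Y$ by giving the total number of these points, which has mean $O(\delta M)$, and then the box and color of each. Hence $H(Y)\ll\delta Mm$. We now fix $\delta$ so small that $H(Y)\le Tm/8$.

\medskip
\noindent{\bf Pinning.}
Put $\kappa_i=H(\bar X_{i+1}\mid Y,\bar X_1,\dots,\bar X_i)$. By exchangeability, $nm\ge\kappa_0\ge\kappa_1\ge\cdots$. With $i_0=\lfloor T/4n\rfloor$, the chain rule and \eqref{total} give
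\[
T\big((n-\tfrac98)m-O(1)\big)\le\sum_{i<T}\kappa_i\le\tfrac14Tm+T\kappa_{i_0}.
\]
As $n\ge3$, we obtain $\kappa_{i_0}\ge3m/2$. By the pigeonhole principle there is an $i<i_0$ with
\[
\kappa_i\ge3m/2,\qquad\kappa_i-\kappa_{i+1}\ll m/M .
\]
Fix this $i$. Put $X=X_{i+1}$ and $\calG=(Y,\bar X_1,\dots,\bar X_i)$. Let $\zeta$ be the law of $\bar X_{i+1}$ given $\calG$; it is also the law of $\bar X_{i+2}$ given $\calG$. For $0\le t\le m\one$ define
\[
b_t:=\zeta(D_t(X)),\qquad H(t):=H(D_t(X)\mid\calG)=-\E\log b_t .
\]
We will contradict the inequality
\begin{equation}\label{lower}
H(m\one)=\kappa_i\ge3m/2 .
\end{equation}

Let $P$ be the joint law of $(\bar X_{i+1},\bar X_{i+2})$ given $\calG$, and let $Q=\zeta\otimes\zeta$. The expected relative entropy of $P$ with respect to $Q$ is $\kappa_i-\kappa_{i+1}$. We have $Q\le2P+2(\sqrt P-\sqrt Q)^2$ pointwise, and $\sum(\sqrt P-\sqrt Q)^2$ is at most a constant times the relative entropy. Using \eqref{density} with $k=2$, we conclude that
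\begin{equation}\label{pair}
\E\int f\,d(\zeta\otimes\zeta)\ll\int_{W^2}f+\frac mM\max f
\end{equation}
for every fixed $f\ge0$ which is constant on products of boxes of $\calD_{m\one}$.

Put $m'=m+nj$ and
\[
\Sigma:=\{u\in\Z^n:|u|=m',\ u_l\ge\sqrt m\text{ for all }l\}.
\]
Then $\#\Sigma\asymp m^{n-1}$, and each $u\in\Sigma$ has all $u_l\le m-\sqrt m$. Take $f(x,y)$ in \eqref{pair} to be the indicator of $y\in D_u(x)$. This gives $\E b_u\ll m/M$, so by Jensen's inequality
\begin{equation}\label{level}
H(u)\ge m-O(\log m)\qquad(u\in\Sigma).
\end{equation}

\medskip
\noindent{\bf Finding heavy boxes.}
Call a vector $t$ \emph{heavy} if $b_t\ge4^{-m'}$. If $t$ is heavy and $0\le s\le t$, then $s$ is heavy. Put $J=\lfloor m^{1/4}\rfloor$. We claim that for $u$ uniform in $\Sigma$, independent of everything else,
\begin{equation}\label{some}
\PP(\text{no $u+Je_l$ is heavy})\ll\sqrt\eps .
\end{equation}

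For $u\in\Sigma$ put $t=u-j\one$ and $\calE_u=W\cap g_t^{-1}\calE(g_t\Theta')$. This is a union of boxes of $\calD_u$. It is determined by $Y$, since $g_t^{-1}$ contracts all distances strongly. The set $g_tW$ consists of $M$ integer translates of $W$, so \eqref{predict} gives
\[
\E\vol(\calE_u)\ll\eps,\qquad\PP(X\notin\calE_u)\ll\eps M/T\ll\eps .
\]
Let $\lambda=\eps^{-1/2}$. The boxes of $\calD_u$ in $\calE_u$ with $\zeta$-mass at most $2n\lambda4^{-m'}$ have total mass at most $2n\lambda\vol(\calE_u)$. Therefore
\begin{equation}\label{large}
\PP\big(b_u\le2n\lambda4^{-m'}\big)\ll\sqrt\eps .
\end{equation}

Next let $f(x,y)$ count those $u\in\Sigma$ for which $y$ lies in $D_u(x)$ but in none of the boxes $D_{u+Je_l}(x)$. For such a $u$, the $V_l$-coordinates of $x$ and $y$ share a cell at level $u_l$ but not at level $u_l+J$. This leaves at most $J$ values for each $u_l$. As $|u|$ is fixed, $f\le J^{n-1}$. Also $\int_{W^2}f\le4^{-m'}\#\Sigma$. By \eqref{pair},
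\[
\frac1{\#\Sigma}\sum_{u\in\Sigma}\E\Big(b_u-\sum_lb_{u+Je_l}\Big)_+\ll4^{-m'}+\frac mM\Big(\frac Jm\Big)^{n-1}\ll4^{-m'}.
\]
The last step uses $n\ge3$ again, which gives $m(J/m)^{n-1}\le m^{-1/2}\le4^{-nj}$.

By Markov's inequality, $b_u-\sum_lb_{u+Je_l}\le n\lambda4^{-m'}$ except with probability $O(\sqrt\eps)$. Together with \eqref{large}, this shows that $\sum_lb_{u+Je_l}\ge n4^{-m'}$ except with probability $O(\sqrt\eps)$. This proves \eqref{some}.

\medskip
\noindent{\bf Prescribing the direction.}
Put $J'=\lfloor m^{1/8}\rfloor$, and let $\eta_l(u)$ be the probability that $u+J'e_l$ is not heavy. We claim that for every $l$,
\begin{equation}\label{every}
\sum_{u\in\Sigma}\eta_l(u)\ll\sqrt\eps\,m^{n-1}.
\end{equation}

If $u+Je_l$ is heavy then so is $u+J'e_l$. For $l'\ne l$, call $u\in\Sigma$ \emph{bad} if $u+Je_{l'}$ is heavy but $u+J'e_l$ is not. Suppose that $u$ is bad and that $u'=u+a(e_{l'}-e_l)\in\Sigma$ with $J'\le a\le J$. Then $u'+J'e_l\le u+Je_{l'}$, so $u'$ is not bad.

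It follows that any $J$ consecutive points on a line in direction $e_{l'}-e_l$ include at most $J'$ bad ones. There are thus $O(m^{n-1}J'/J)=o(m^{n-1})$ bad points for each $l'$, and \eqref{every} follows from \eqref{some}.

The partition $\calD_{u+J'e_l}$ has $4^{m'+J'}$ boxes in $W$, and at most $4^{m'}$ of them have $\zeta$-mass at least $4^{-m'}$. Conditioning on whether $X$ lies in one of the latter, we find that $H(u+J'e_l)\le m'+\eta_l(u)J'+1$.

Now let $v\ge u$ with $v_l=u_l$ and $v+J'e_l\le m\one$. The differences $H(v+J'e_l)-H(v)$ and $H(u+J'e_l)-H(u)$ are conditional entropies of the same random variable, namely the cell of the $V_l$-coordinate of $X$ at level $u_l+J'$. The first is conditioned on more information. So by \eqref{level},
\begin{equation}\label{step}
H(v+J'e_l)-H(v)\le\eta_l(u)J'+O(\log m).
\end{equation}

\medskip
\noindent{\bf Bounding the entropy.}
Put $\gamma=1/(4n+4)$ and $a_0=\lceil(1+\gamma)m/n\rceil$. Trivially $H(a_0\one)\le(1+\gamma)m+n$. We pass from $a_0\one$ to $m\one$ by raising one coordinate at a time.

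Consider the $l$th coordinate and an integer $a\in[a_0,(1-\gamma)m]$. Let $\Sigma_{l,a}$ consist of those $u\in\Sigma$ with $u_l=a$ and all other coordinates at most $a_0$. The mean of the other coordinates must be $(m'-a)/(n-1)$, which lies in $[\gamma m/n,m/n]$. Every choice of them with the right sum, each within $\gamma m/2n$ of this mean, is allowed. Hence $\#\Sigma_{l,a}\gg m^{n-2}$.

Let $\eta_{l,a}$ be the minimum of $\eta_l$ on $\Sigma_{l,a}$. By \eqref{every}, $\sum_a\eta_{l,a}\ll\sqrt\eps\,m$. We may therefore choose a residue class modulo $J'$ over which the $\eta_{l,a}$ sum to $O(\sqrt\eps\,m/J')$.

Raise the $l$th coordinate in steps of length $J'$ starting at the values $a$ in this class. The other coordinates of the current vector $v$ are at least $a_0$, so \eqref{step} applies with the best $u\in\Sigma_{l,a}$. These steps add $O(\sqrt\eps\,m)+o(m)$ to the entropy. At most $\gamma m+J'$ unit steps remain, and each adds at most $1$. Summing over $l$, we obtain
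\[
H(m\one)\le\big(1+(n+1)\gamma+O(\sqrt\eps)+o(1)\big)m=\big(\tfrac54+O(\sqrt\eps)+o(1)\big)m .
\]
For small $\eps$ this contradicts \eqref{lower}.
\end{proof}

\section{Proof of Theorem \ref{thm_rigid}}\label{sec_rigid}

\noindent{\bf Reduction to admissible processes.}
Choose $a$ uniformly from a fundamental domain for $A/\Gamma$, independently of $\Xi$. The process $a\Xi$ is $A$-invariant, and hence admissible.

A stationary process is mixed Poisson exactly when almost all of its ergodic components under translation are Poisson. The components of $a\Xi$ are the images under $a$ of those of $\Xi$. So if $a\Xi$ is mixed Poisson, then so is $\Xi$. We may therefore assume that $\Xi$ is admissible.

\medskip
\noindent{\bf Invariant functions.}
Let $\calI$ be the $\sigma$-algebra of Borel sets of configurations which are invariant under translations and under $\Lambda$. We use Mautner's argument to show that every $\Lambda$-invariant $\Phi\in L^2(\PP)$ agrees almost everywhere with an $\calI$-measurable function.

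Let $T_v$ be translation by $v\in V_i$, and choose $g\in\Lambda$ contracting $V_i$. Then
\[
\|\Phi\circ T_v-\Phi\|_2=\|\Phi\circ T_{g^pv}-\Phi\|_2\longrightarrow0\qquad(p\to\infty).
\]
So $\Phi$ is invariant under all translations. It has a strictly invariant version by \cite{zimmer}, Appendix B.

Let $Z_c$ be the conditional expectation, given $\calI$, of the number of points of color $c$ in $W$. By \eqref{moment} it has all moments. For a function $\psi$ on $(V\times\calC)^k$, let $S_\psi(\Xi)$ be the sum of $\psi$ over $k$-tuples of distinct points of $\Xi$, and put
\[
I_\psi:=\sum_{c_1,\dots,c_k}Z_{c_1}\cdots Z_{c_k}\int_{V^k}\psi(x_1,c_1,\dots,x_k,c_k)\,dx .
\]
We prove by induction on $k$ that
\begin{equation}\label{induct}
\E[Q\,S_\psi]=\E[Q\,I_\psi]
\end{equation}
for all Borel $\psi\ge0$ and all bounded $\calI$-measurable $Q\ge0$. This says that the factorial moment measures of $\Xi$, given $\calI$, are those of a Poisson process. They determine its law (\cite{LP}, Chapter 4), so the theorem will follow.

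For $k=1$, \eqref{induct} holds by translation invariance. Assume it for some $k$, and let $\varphi$ be real and continuous with compact support in $(V^\times\times\calC)^k$. Let $S^R(\Xi)$ be the average of $S_\varphi(g_t\Xi)$ over those $g_t\in\Lambda$ with $\max|t_i|\le R$.

By the mean ergodic theorem, the first part of this step, and the induction hypothesis, $S^R\to I_\varphi$ in $L^2(\PP)$. We also have $S_\varphi\in L^2(\PP^0)$ by \eqref{moment}. Hence $S^R$ converges in $L^2(\PP^0)$ to a $\Lambda$-invariant function $\bar S$.

\medskip
\noindent{\bf The two limits agree.}
We claim that $\bar S=I_\varphi$ almost everywhere with respect to $\PP^0$. Suppose not. Changing the sign of $\varphi$ if necessary, we find $\alpha<\beta$ with $\PP^0(I_\varphi<\alpha,\ \bar S>\beta)>0$.

Condition $\Xi$ on the event $\{I_\varphi<\alpha\}\in\calI$, which has positive probability. The new process is admissible, with a larger $C_0$, and both convergence statements persist. Let $\delta$ and $\eps$ be given by Proposition \ref{prop_key} for $\calS=\{\bar S>\beta\}$.

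Given $\Xi$, the variable $S_\varphi(g_t\Xi')$ has mean $\delta^kS_\varphi(g_t\Xi)$ and is bounded by $S_{|\varphi|}(g_t\Xi)$. It involves only points in $g_t^{-1}E$, for a fixed compact $E\subset V^\times$. Each of these sets meets boundedly many of the others, so each of the variables is conditionally independent of all but boundedly many of the others. Therefore $S^R(\Xi')-\delta^kS^R(\Xi)\to0$ in mean square, both under $\PP$ and under $\PP^0$.

Put $\theta=\delta^k(\alpha+\beta)/2$. For large $R$ we now have
\[
\PP\big(S^R(\Xi')\ge\theta\big)<\eps,\qquad\E\,\#\{x\in\Xi_1\cap W:S^R(\Xi'-x)\le\theta\}<\eps .
\]
Let $[x]$ be the lower corner of $D_{j\one}(x)$. Let $[\Xi']$ be obtained by rounding each point in this way, keeping multiplicities. Then
\[
\calE:=\{x:S^R([\Xi']-[x])>\theta\}
\]
is a local set of depth $j$. Since $\varphi$ is continuous, $S^R([\Xi']-[x])\to S^R(\Xi'-x)$ as $j\to\infty$. By Fatou's lemma, $\calE$ satisfies \eqref{predict} for large $j$. This contradicts Proposition \ref{prop_key}, and proves the claim.

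\medskip
\noindent{\bf The inductive step.}
Return to the unconditioned process. Let $\chi_c$ be the indicator that the point at the origin has color $c$. As $Q\chi_c$ is $\Lambda$-invariant,
\[
\int Q\chi_cS_\varphi\,d\PP^0=\int Q\chi_c\bar S\,d\PP^0=\int Q\chi_cI_\varphi\,d\PP^0=\E[Q\,Z_cI_\varphi].
\]
By the definition of $\PP^0$ and stationarity, this is \eqref{induct} for $k+1$ and for the functions
\[
\psi=f(x_0)\,1_{c_0=c}\;\varphi(x_1-x_0,c_1,\dots,x_k-x_0,c_k),\qquad f\in C_c(V).
\]
These functions determine a Radon measure on the open set where all $x_i-x_0\in V^\times$. The complement of that set has volume zero, and both sides of \eqref{induct} are absolutely continuous. This completes the induction. \qed

\section{Proofs of Theorems \ref{thm_poisson}--\ref{thm_spacings}}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_poisson}]
By Lemma \ref{lem_count}, choosing $x$ from $R^*$ instead of $R(N)$ changes the law of $\Xi_N$ by $o(1)$ in total variation. We make this change.

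Proposition \ref{prop_sieve} with $k=1$ and $\mfq=(1)$ shows that the laws of the $\Xi_N$ are tight. Let $\Xi$ be a limit along a subsequence. The number of tuples in an open box is lower semicontinuous, so $\Xi$ inherits the bounds of Proposition \ref{prop_sieve}. In particular \eqref{moment} holds with $C_0=2$.

Let $\Gamma$ be a subgroup of finite index in $\calO_K^\times$ which preserves the colors. It is a cocompact lattice in $A$ by Dirichlet's theorem. Replacing $x$ by $ux$, with $u\in\Gamma$, multiplies $\Xi_N$ by $u$. Replacing $x$ by $x+Lv$ translates $\Xi_N$ by $-v$.

For fixed $u$, $v$ and $\eps>0$, both maps send
\[
R_-:=R\big((1-\eps)N,2\sqrt{\log N}\big)
\]
into $R^*$ when $N$ is large. By Lemma \ref{lem_count} they change the law of $x$ by $o(1)$. So $\Xi$ has the invariance required in Theorem \ref{thm_rigid}, and is mixed Poisson.

It remains to pass from a random location to a random prime. Let $B$ be a ball of volume $1$. Let $\Phi$ be a bounded Borel function on configurations with a point at the origin, continuous almost everywhere for the Palm measure of $\Xi$. Then
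\[
\E\sum_{y\in\Xi_N\cap B}\Phi(\Xi_N-y)=\sum_{\pi\in\calP}\Phi\Big(\frac{\calP-\pi}L\Big)\frac{\vol(R^*\cap(\pi-LB))}{\vol(R^*)} .
\]
The weight on the right equals $L^d/\vol(R^*)\sim1/\#\calP(N)$ for $\pi\in R_-$. It is never larger, and it vanishes outside $R((1+\eps)N,0)$. The sums on the left are uniformly integrable, by Proposition \ref{prop_sieve} with $k=2$. Lemma \ref{lem_count} and the Mecke formula (\cite{LP}, Theorem 4.1) now give, along the subsequence,
\begin{equation}\label{palm}
\frac1{\#\calP(N)}\sum_{\pi\in\calP(N)}\Phi\Big(\frac{\calP-\pi}L\Big)\longrightarrow\sum_c\E\big[Z_c\,\Phi(\Xi\cup\{(0,c)\})\big].
\end{equation}
Taking $\Phi=\chi_c$ proves the last assertion of the theorem.
\end{proof}

Put $Z=\sum_cZ_c$, so that $\E Z=1$. On the event $Z>0$, the distances from the origin to the points of $\Xi$ are almost surely distinct. So \eqref{palm} shows that ties among the first few neighbors have density zero. Given the intensities, the colors of successive neighbors are independent, with probabilities $Z_c/Z$. Thus the proportion of $\pi$ for which $\pi_0,\dots,\pi_{k-1}$ have colors $c_0,\dots,c_{k-1}$ tends, along the subsequence, to
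\begin{equation}\label{frequency}
\E\big[Z_{c_0}\cdots Z_{c_{k-1}}Z^{1-k}\big].
\end{equation}
The integrand is read as $0$ when $Z=0$.

\begin{proof}[Proof of Theorem \ref{thm_bubbles}]
Use the two colors $\calA$ and $\calP\setminus\calA$. Choose a sequence $N\to\infty$ which attains the lower density in question and along which $\Xi_N$ converges. By H\"older's inequality,
\[
\delta^k\le(\E Z_\calA)^k\le\E\big[Z_\calA^kZ^{1-k}\big](\E Z)^{k-1}.
\]
The right side is the frequency \eqref{frequency}. For a residue class, $\delta=1/\phi(\mfq)$ by Lemma \ref{lem_count}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_patterns}]
Color the primes by their classes modulo $\mfq$, and take any limit. The classes which are not reduced have intensity zero. For $a\in(\calO_K/\mfq)^\times$ put $f(a)=\phi(\mfq)Z_a$. The mean of $f$ over $a$ is $Z$. By Lemma \ref{lem_count} and Proposition \ref{prop_sieve},
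\[
\E f(a)=1,\qquad\E f(a)^2\le8 .
\]
By Cauchy--Schwarz, $\PP(Z_a>0)\ge1/8$. Hence there is a set of at least $\phi(\mfq)/8$ classes whose intensities are, with positive probability, all positive. The last assertion follows from \eqref{frequency}.

Now let $\mfq=\mfq_1\cdots\mfq_s$, with the $\mfq_i$ exceptional and pairwise coprime. Let $f_i(a)$ be the mean of $f$ over the reduced classes congruent to $a$ modulo $\mfq_i$. By the Chinese remainder theorem, the functions $f_i-Z$ are projections of $f$ onto mutually orthogonal subspaces, all orthogonal to the constants.

Some pattern modulo $\mfq_i$ has density zero, so by \eqref{frequency} the function $f_i$ almost surely vanishes on some class modulo $\mfq_i$. A function on $\phi(\mfq_i)$ points which has mean $Z$ and vanishes somewhere has variance at least $Z^2/(\phi(\mfq_i)-1)$. Bessel's inequality therefore gives
\[
8\ge\E Z^2\Big(1+\sum_i\frac1{\phi(\mfq_i)-1}\Big).
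\]
Since $\E Z^2\ge1$, the sum is at most $7$. This holds for every finite subfamily, and so for the whole family.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_spacings}]
Use one color. By Lemma \ref{lem_count}, $\log\Ht(\pi)\sim\log N$ for almost all $\pi\in\calP(N)$. By \eqref{palm}, along any convergent subsequence $(s_1,\dots,s_{k+1})$ tends in distribution to $(\sigma_1,\dots,\sigma_{k+1})/Z^*$. Here $\sigma_1<\sigma_2<\cdots$ is a Poisson process of rate $1$ on $(0,\infty)$, and $Z^*>0$ is independent of it and has the law of $Z$ weighted by $Z$.

The ratios $\sigma_j/\sigma_{j+1}$ are independent, with distribution functions $t^j$, and they do not involve $Z^*$. All subsequences thus give the same limit, which proves the first assertion.

For the second, choose a convergent subsequence which attains the lower density. That density is then $\E[Z(e^{-\alpha Z}-e^{-\beta Z})]$, which is positive because $\E Z=1$.
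\end{proof}

\begin{thebibliography}{99}

\bibitem{BFT} W. D. Banks, T. Freiberg, and C. L. Turnage-Butterbaugh, \emph{Consecutive primes in tuples}, Acta Arith. \textbf{167} (2015).

\bibitem{CHLPT} A. Castillo, C. Hall, R. J. Lemke Oliver, P. Pollack, and L. Thompson, \emph{Bounded gaps between primes in number fields and function fields}, Proc. Amer. Math. Soc. \textbf{143} (2015).

\bibitem{EKL} M. Einsiedler, A. Katok, and E. Lindenstrauss, \emph{Invariant measures and the set of exceptions to Littlewood's conjecture}, Ann. of Math. \textbf{164} (2006).

\bibitem{FM} M. Fr\k{a}czyk and S. Machado, \emph{$\mathrm{ASL}_n(\Z)$ invariant random subsets of $\Z^n$}, arXiv:2605.16921.

\bibitem{gallagher} P. X. Gallagher, \emph{On the distribution of primes in short intervals}, Mathematika \textbf{23} (1976).

\bibitem{HR} H. Halberstam and H.-E. Richert, \emph{Sieve methods}, Academic Press, 1974.

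\bibitem{KRR} V. Kuperberg, B. Rodgers, and E. Roditty-Gershon, \emph{Sums of singular series and primes in short intervals in algebraic number fields}, arXiv:2001.09513.

\bibitem{lang} S. Lang, \emph{Algebraic number theory}, 2nd ed., Springer, 1994.

\bibitem{LP} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.

\bibitem{lau1} C. F. Lau, \emph{Residue class patterns of consecutive primes}, arXiv:2409.12819.

\bibitem{lau2} C. F. Lau, \emph{Limit points of normalised prime gaps under the Elliott--Halberstam conjecture}, arXiv:2612.45187.

\bibitem{LOS} R. J. Lemke Oliver and K. Soundararajan, \emph{Unexpected biases in the distribution of consecutive primes}, Proc. Natl. Acad. Sci. USA \textbf{113} (2016).

\bibitem{maynard} J. Maynard, \emph{Dense clusters of primes in subsets}, Compos. Math. \textbf{152} (2016).

\bibitem{montanari} A. Montanari, \emph{Estimating random variables from random sparse observations}, Eur. Trans. Telecommun. \textbf{19} (2008).

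\bibitem{openai} OpenAI, \emph{Positive lower density of large prime gaps}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem{RT} P. Raghavendra and N. Tan, \emph{Approximating CSPs with global cardinality constraints using SDP hierarchies}, Proc. 23rd ACM--SIAM Symposium on Discrete Algorithms, 2012.

\bibitem{rudolph} D. J. Rudolph, \emph{$\times2$ and $\times3$ invariant measures and entropy}, Ergodic Theory Dynam. Systems \textbf{10} (1990).

\bibitem{shiu} D. K. L. Shiu, \emph{Strings of congruent primes}, J. London Math. Soc. \textbf{61} (2000).

\bibitem{thorne} F. Thorne, \emph{Bubbles of congruent primes}, Math. Proc. Cambridge Philos. Soc. \textbf{157} (2014).

\bibitem{thorner} J. Thorner, \emph{Bounded gaps between primes in Chebotarev sets}, arXiv:1401.6677.

\bibitem{zimmer} R. J. Zimmer, \emph{Ergodic theory and semisimple groups}, Birkh\"auser, 1984.

\end{thebibliography}

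\end{document}
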